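\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\Gamma}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\rb}{\bar\rho}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
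\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Rl}{R^{\mathrm{loc}}}

\title{Non-vanishing of the derivative of the symmetric square $p$-adic $L$-function at almost all admissible levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $f$ be a newform of weight $k$, squarefree level and trivial Nebentypus which is Steinberg at $p$. Rosso computed the derivative of $L_p(s,\Sym^2f)$ at its trivial zero. This proves Benois' conjecture except for the non-vanishing of the $\Ll$-invariant.

We fix $k$, a prime $p\geq 7$ and a residual representation with large image, and raise the level at admissible primes. For a set of such levels of natural density one, we prove that every newform with this residual representation has non-zero $\Ll$-invariant. The full conjecture therefore holds for these forms. We also prove the non-vanishing for forms of level prime to $p$.

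\tableofcontents

\section{Introduction}

This paper concerns the part of Benois' conjecture on trivial zeros which the known derivative formulae for the symmetric square leave open.

Let us state the conjecture in the case at hand. Fix an odd prime $p$ and embeddings of $\Qb$ in $\mathbb C$ and $\Qb_p$. Let $f$ be a newform of even weight $k\geq2$ for $\G_0(N)$, with $N$ squarefree and divisible by $p$, and let $\rho_f$ be its $p$-adic Galois representation. Write $L_p(s,\Sym^2f)$ for the branch of the $p$-adic $L$-function of \cite{Ros} which has a trivial zero at $s=k-1$. Greenberg \cite{Gr}, in the ordinary case, and Benois \cite{Ben}, in general, attach to this zero a number $\Ll(f)$ and predict the following.

\begin{conj}\label{conj}
Let $C(f)\neq0$ be the product of the inverse period and of the non-vanishing factors in the interpolation formula at $s=k-1$. Then
\begin{itemize}
\item[(a)] $L_p'(k-1,\Sym^2f)=\Ll(f)\,C(f)\,L(k-1,\Sym^2f)$;
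\item[(b)] $\Ll(f)\neq0$.
\end{itemize}
\end{conj}

The complex value in (a) is a non-zero multiple of the Petersson norm of $f$, so the conjecture implies that the zero is simple. Part (a) was proved by Rosso, first for even $N$ \cite[Theorem 1.3]{Ros} and then for all squarefree $N$ \cite[Theorem 1.2]{Ros2}. For ordinary forms see also Dasgupta \cite{Das} and, in weight two, Barrera Salazar, Graham and Williams \cite{BGW}.

Much less is known about (b). If $a_p(\kappa)$ is the $U_p$-eigenvalue along the Coleman family through $f$, then by \cite{Ben2,Mok}
\begin{equation}\label{Linv}
\Ll(f)=-2\,a_p'(k)/a_p(k),
\end{equation}
and by \cite{Col} this is the Fontaine--Mazur invariant of $\rho_f$ at $p$. It is non-zero when $f$ comes from an elliptic curve, by the transcendence theorem of \cite{BDGP}. At fixed level and for growing weight, its valuations are studied in \cite{BP,An}. Here we fix the weight and let the level vary.

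Let $p\geq7$. Let $f_0$ be a newform of weight $k$ for $\G_0(N)$, with $N$ squarefree, such that the image of $\rb_{f_0}$ contains a conjugate of $\mathrm{SL}_2(\F_p)$. Write $\rb$ for the projectivization of $\rb_{f_0}$. As in \cite{BD}, a prime $q\nmid Np$ is \emph{admissible} if $q\not\equiv\pm1\bmod p$ and the eigenvalues of $\rb_{f_0}(\Fr_q)$ have ratio $q$. Let $\Qq$ be the set of squarefree products of admissible primes. We say that \emph{almost all} $Q\in\Qq$ have a property if the proportion of $Q\in\Qq\cap[1,X]$ having it tends to $1$. Let $\Ff(Q)$ be the set of newforms of weight $k$ for $\G_0(NQ)$ whose projective residual representation is $\rb$. It contains all the newforms of this weight and level which are congruent to $f_0$. Our main result is the following.

\begin{theo}\label{main}
Suppose that $p\mid N$. For almost all $Q\in\Qq$, the set $\Ff(Q)$ is non-empty and Conjecture \ref{conj} holds in full for every $f\in\Ff(Q)$. In particular $L_p(s,\Sym^2f)$ has a simple zero at $s=k-1$.
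\end{theo}

There is no restriction on the weight, on the coefficient field of $f$, or on the restriction of $\rb$ at $p$.

When the level is prime to $p$, each $p$-stabilization of $f$ also gives a trivial zero. For non-critical slope its $\Ll$-invariant is again given by \eqref{Linv}, but it is no longer a local invariant. We can treat this case too.

\begin{theo}\label{cris}
Suppose that $p\nmid N$. For almost all $Q\in\Qq$, the set $\Ff(Q)$ is non-empty and the following holds. At every $p$-stabilization of slope $<k-1$ of every $f\in\Ff(Q)$, the eigencurve is \'etale over the weight space and $a_p'(k)\neq0$.
\end{theo}

For the ordinary forms among these, Theorem \ref{cris} and \cite{Das} give Greenberg's conjecture in full.

We do not prove (b) for every individual form. Nor do we treat levels with many prime factors $q\equiv\pm1\bmod p$, or residual representations with small image.

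The proof uses no transcendence theory. In the Steinberg case, the equation $\Ll(f)=0$ determines $\rho_f$ at $p$ up to twist. Prescribing this local representation gives a global deformation problem with one equation too many, and we show that its equations behave like random power series as $Q$ varies. For this we count, on average over $Q$, the lifts of $\rb$ to any finite ring. The lifts along a small extension are the solutions of a linear system, whose coefficients are symbols attached to pairs of primes dividing $Q$. We have no control on the diagonal symbols, but the others oscillate enough.

Several ingredients come from earlier work. The local conditions are Ramakrishna's \cite{Ram}, and reciprocity between two auxiliary primes is used in \cite{KLR}. Computing moments through bilinear sums goes back to Heath-Brown \cite{HB}, and the division of the integers into grids is taken from Smith \cite{Smi}. Counting surjections is the usual tool of Cohen--Lenstra theory, see \cite{SW}. Lemma \ref{cheb} is a simple instance of the Chebotarev theorem for almost all fields of a family, in the spirit of \cite{PTW}.

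\section{Deformations with Steinberg ramification}

In this section we collect the Galois cohomology that we need. The material is mostly standard.

\subsection{Admissible primes}

Let $p\geq7$, $G=\mathrm{PGL}_2$ and $\G=\Gal(\Qb/\Q)$. We write $\G_v$ for a decomposition group and $\G_\Sigma$ for the largest quotient unramified outside $\Sigma$. Let $\F$ be a finite field of characteristic $p$, with Witt ring $W$. Let $\rb:\G\to G(\F)$ be non-trivial on complex conjugation, with image containing $\mathrm{PSL}_2(\F)$. By Dickson's classification, the representation of the introduction is of this form. Fix a finite set $S$ containing $p$, $\infty$ and the ramified primes. Admissible primes are taken outside $S$, and we identify $Q\in\Qq$ with its set of prime factors.

A \emph{ring} will be a complete Noetherian local $W$-algebra with residue field $\F$. We put $\Gh(A)=\ker(G(A)\to G(\F))$. It has $|\m_A|^3$ elements if $A$ is finite.

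Let $V$ be the adjoint representation of $\rb$, let $V^*=V(1)$, and let $K$ be the field cut out by $\rb$ and $\mu_p$. The $\F_p[\mathrm{PSL}_2(\F)]$-module $V$ is simple with endomorphism ring $\F$. Moreover $[V,V]=V$, and $H^1(\mathrm{PSL}_2(\F),V)=0$ by \cite[Lemma 2.48]{DDT}. The abelianization of $\rb(\G)$ has order at most $2$, so some element of $\ker\rb$ acts on $\mu_p$ by $4$. Hence $V\not\cong V^*$ as $\F_p[\G]$-modules. It also follows that admissible primes $q\equiv4\bmod p$ exist, so the admissible primes have a density $\delta>0$.

Choose a representative $\sigma$ of each admissible class in $\Gal(K/\Q)$. Its order divides $p-1$, and we write $K_\sigma$ for its fixed field. For admissible $q$, choose $\G_q$ so that $\Fr_q$ maps to one of these representatives. Since $q^2\not\equiv1\bmod p$, any lift $\rho$ of $\rb|_{\G_q}$ has, in a suitable basis, the form
\[
\rho(\Fr_q)=\begin{pmatrix}q(1+x)&0\\0&1\end{pmatrix},\qquad
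\rho(\tau)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad x,u\in\m_A,\quad xu=0,
\]
where $\tau$ generates tame inertia. We put $x_q(\rho)=x$ and call $\rho$ \emph{special} if $x=0$. Special lifts extend to special lifts along any surjection of rings.

If $\iota\in\m_A$ is killed by $\m_A$ and $h$ is a cocycle with values in $V$, then
\[
x_q((1+\iota h)\rho)=x_q(\rho)+\iota\,x_q(h),
\]
where $x_q(h)$ is the image of $h(\Fr_q)$ in $V/(\sigma-1)V=\F$. The plane $H^1(\G_q,V)$ is the direct sum of the unramified line and of $\ker x_q$. For an unramified class $g\in H^1(\G_q,V^*)$, let $x_q^*(g)$ be the image of $g(\Fr_q)$ in the line $V^*/(\sigma-1)V^*$, which we identify with $\F$. It vanishes exactly when $g$ does.

We say that a lift $\rho:\G\to G(A)$ to a finite ring is \emph{full} if its image contains $\Gh(A)$.

\begin{lemma}\label{full}
If every surjection $A\to\F[\eps]$ carries $\rho$ to a non-trivial deformation, then $\rho$ is full.
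\end{lemma}
\begin{proof}
As $[V,V]=V$, taking commutators reduces us to the case $\m_A^2=0$. Then $\rho(\G)\cap\Gh(A)=V\otimes I$ for an ideal $I\subset\m_A$. If $I\neq\m_A$, there is a quotient of $A$ of length two over which $\rho$ factors through $\rb(\G)$. This quotient is not $\F[\eps]$, because $H^1(\rb(\G),V)=0$. It is not $W/p^2$, because a non-trivial unipotent element of $G(\F)$ has no lift of order $p$ to $G(W/p^2)$.
\end{proof}

For a lift $\rho$ to a finite ring killed by $p^a$, let $E_\rho$ be the field cut out by $\rho$ and $\mu_{p^a}$. For $g\in H^1(\G,V^*)$, let $E_{\rho,g}$ be the extension of $E_\rho$ cut out by $g$. These are $p$-extensions of $K$, Galois over $\Q$.

\begin{lemma}\label{dens}
Let $\rho$ be full and $g\neq0$. The admissible primes with $x_q(\rho)=0$ have density $\delta/|\m_A|$. Among them, those with $g|_{\G_q}=0$ have relative density $1/|\F|$. These sets are defined by Frobenius conditions in $E_\rho$ and $E_{\rho,g}$ respectively.
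\end{lemma}
\begin{proof}
The group $\Gh(A)$ is a successive extension of copies of $V$, so it lies in the commutator subgroup of $\rho(\G)$. Thus $\Gal(E_\rho/K(\mu_{p^a}))=\Gh(A)$. The ratio of the eigenvalues is uniformly distributed over the lifts of $\rb(\sigma)$ to $G(A)$, which gives the first claim.

Next, some element of $\ker\rho$ acts on $\mu_{p^a}$ by $4$. It is central in $\Gal(E_\rho/\Q)$ and acts on $V^*$ by $4$, so $H^1(\Gal(E_\rho/\Q),V^*)=0$. As $V^*$ is simple, $g$ identifies $\Gal(E_{\rho,g}/E_\rho)$ with $V^*$. This gives the second claim.
\end{proof}

\subsection{Selmer groups and deformation rings}

For $Q\in\Qq$, define $\Hh_v\subset H^1(\G_v,V)$ to be $0$ if $v\in S$, $\ker x_v$ if $v\mid Q$, and the unramified subspace otherwise. Let $\Sel_Q$ be the corresponding Selmer group and $\Sel_Q^*\subset H^1(\G,V^*)$ the dual one. The Greenberg--Wiles formula reads
\begin{equation}\label{GW}
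|\Sel_Q^*|=h_S\,|\Sel_Q|,\qquad h_S=\prod_{v\in S}|H^0(\G_v,V)|.
\end{equation}

Non-zero classes in $H^1(\G,V)$ and $H^1(\G,V^*)$ remain non-zero over $K$. We can therefore choose a finite set $S^+\supset S$ such that no non-zero class in $H^1(\G_{S^+},V)$ or $H^1(\G_{S^+},V^*)$ is trivial at all places of $S^+$. By Poitou--Tate duality this has two consequences.

First, for finite $\Sigma\supset S^+$, a class in $H^2(\G_\Sigma,V)$ which is locally trivial is zero. Second, for each admissible $q\notin S^+$ there are classes
\[
h_q\in H^1(\G_{S^+\cup\{q\}},V),\qquad g_q\in H^1(\G_{S^+\cup\{q\}},V^*)
\]
which are ramified at $q$. We fix them, scaled so that the local pairings with unramified classes are $\langle h_q,g\rangle_q=x_q^*(g)$ and $\langle h,g_q\rangle_q=x_q(h)$. For $q\neq q'$, global reciprocity gives
\begin{equation}\label{rec}
x_q(h_{q'})=-x_{q'}^*(g_q)-\sum_{v\in S^+}\langle h_{q'},g_q\rangle_v.
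\end{equation}

A \emph{local condition} at $v\in S$ is a non-zero quotient $R_v$ of the universal lifting ring $R_v^\square$ of $\rb|_{\G_v}$ which is stable under conjugation by $\Gh$. Fix local conditions, and put $\Rl=\widehat\bigotimes_{v\in S}R_v$. Let $R_Q$ be the universal ring for deformations of $\rb$ which satisfy these conditions, are special at $Q$, and are unramified elsewhere. Choose a universal lift $\rho_Q$. For $\gamma\in\Gh(R_Q)^S$, the lifts $\gamma_v\rho_Q|_{\G_v}\gamma_v^{-1}$ make $R_Q$ an $\Rl$-algebra, denoted $R_{Q,\gamma}$. The following presentation is of the kind introduced by B\"ockle and Kisin.

\begin{lemma}\label{pres}
Let $a\geq\dim_\F\Sel_Q^*$, $b=a+3|S|$ and $\Lambda=\Rl[[z_1,\dots,z_a]]$. Then $R_{Q,\gamma}\cong\Lambda/(\phi_1,\dots,\phi_b)$ for some $\phi_i\in\m_\Lambda$.
\end{lemma}
\begin{proof}
We may assume that $a=\dim\Sel_Q^*$. Let $R$ classify the pairs $(\rho,\gamma)$ up to conjugation. It is a power series ring in $3|S|$ variables over $R_Q$, and $R_{Q,\gamma}$ is its quotient by $3|S|$ elements. Its tangent space relative to $\Rl$ has $h_S|\Sel_Q|=|\F|^a$ elements. So $R=\Lambda/I$, and we must show that $\dim I/\m_\Lambda I\leq a$.

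Let $\Sigma=S^+\cup Q$. The universal representation lifts locally to $\Lambda/\m_\Lambda I$, hence it lifts as a representation of $\G_\Sigma$. We want a lift which is special at $Q$, unramified outside $S\cup Q$, and compatible with the $\Rl$-structure. The obstruction lies in
\[
\mathrm{coker}\Big(H^1(\G_\Sigma,V)\to\bigoplus_{v\in\Sigma}H^1(\G_v,V)/\Hh_v\Big)\otimes I/\m_\Lambda I.
\]
By Poitou--Tate the cokernel has dimension at most $a$. If $\dim I/\m_\Lambda I>a$, the obstruction vanishes over $\Lambda/I'$ for some ideal $I'\subsetneq I$. Then $\Lambda/I'\to R$ has a section over $\Rl$. This section is surjective on relative cotangent spaces, hence surjective, which is absurd.
\end{proof}

\section{Equidistribution in the level}

In this section we prove the analytic estimates. Let $X$ be large, and put
\[
L=\log X,\qquad\lambda=\log L,\qquad y=\exp(\lambda^3).
\]
Implied constants may depend on $\rb$, $S$ and any parameter said to be fixed. We write $\EE$ for an average, and $\psi$ for a fixed non-trivial additive character of $\F$.

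\subsection{Character sums}

Cover $(y,X]$ by $O(L^4)$ consecutive intervals of the form $(P,(1+L^{-3})P]$. The set of admissible primes in such an interval is called a \emph{block}. By the Chebotarev theorem for $K$ it has $\gg PL^{-4}$ elements. For an Artin character $\chi$, put $\chi(\q)=\chi(\Fr_\q)$ if $\chi$ is unramified at $\q$, and $\chi(\q)=0$ otherwise. The next lemma is proved in the Appendix.

\begin{lemma}\label{sieve}
Fix a number field $K_0$ and constants $d,B$. Let $1\leq Y\leq X^B$ and $y\leq P\leq X$. Let $|a_\q|\leq1$ be indexed by the primes of $K_0$ of norm in $(P,2P]$. Consider the irreducible Artin characters $\chi$ of $K_0$ which factor through a supersolvable group of order at most $d$ and have conductor of norm at most $Y$. At most $L^{O(1)}Y^{o(1)}$ of them satisfy $|\sum_\q a_\q\chi(\q)|\geq PL^{-B}$.
\end{lemma}

\begin{lemma}\label{bil}
Let $\B\neq\B'$ be blocks, let $\alpha,\alpha'$ be functions on them of modulus at most $1$, and let $(a,b)\in\F^2\setminus\{0\}$. For every fixed $B$,
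\[
\EE_{q\in\B,\,q'\in\B'}\ \alpha(q)\alpha'(q')\,\psi\big(a\,x_{q'}(h_q)+b\,x_q(h_{q'})\big)\ll L^{-B}.
\]
\end{lemma}
\begin{proof}
Splitting the sum into $O(1)$ parts, we may fix the element $\sigma$ attached to $q'$ and the restrictions of $h_{q'}$ at $S^+$. By \eqref{rec}, the last factor is then a function of $q$ times $\chi_q(\q')$. Here $\q'$ is the chosen degree one prime of $K_\sigma$ above $q'$, and $\chi_q$ is the character of $\Gal(\Qb/K_\sigma)$ obtained by composing $(h_q,g_q)$ with
\[
V\oplus V^*\to V/(\sigma-1)V\oplus V^*/(\sigma-1)V^*=\F^2,\qquad(x,x^*)\mapsto\psi(ax-bx^*).
\]
It is unramified outside $S^+\cup\{q\}$ and its conductor has norm $\ll q^{O(1)}$.

Under $(h_q,g_q)$, the inertia groups at $q$ generate a submodule of $V\oplus V^*$ with non-zero projections. As $V$ and $V^*$ are simple and non-isomorphic, this submodule is everything. So $\chi_q$ is ramified above $q$, and the $\chi_q$ are distinct.

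Let $P$ be the size of the primes of $\B$. By Lemma \ref{sieve}, the average over $q'$ is $O(L^{-B})$ for all but $L^{O(1)}P^{o(1)}$ values of $q$. These values are negligible since $P\geq y$.
\end{proof}

\begin{lemma}\label{cheb}
Fix $d$. There is a set $\mathcal E$ of integers with $\sum_{e\in\mathcal E}1/e\leq L^{-2}$ and the following property. Let $Q\in\Qq\cap[1,X]$ have no divisor in $\mathcal E$. Let $E$ be a $p$-extension of $K$, Galois of degree at most $d$ over $\Q$ and unramified outside $S^+\cup Q$. Then, in every block, the proportion of primes satisfying a given Frobenius condition in $E$ equals its density among the admissible primes, up to $O(1/L)$.
\end{lemma}
\begin{proof}
The group $\Gal(E/K_\sigma)$ has a normal $p$-subgroup with cyclic quotient of order dividing $p-1$, so it is supersolvable. All primes in the class of $\sigma$ lie below the same number of degree one primes of $K_\sigma$ with Frobenius $\sigma$ in $K/K_\sigma$. After expanding in characters, it is thus enough to have
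\[
\Big|\sum_\q\chi(\q)\Big|<PL^{-5}
\]
for each non-trivial irreducible character $\chi$ of $\Gal(E/K_\sigma)$, the sum being over the degree one primes with norm in one of our intervals.

Let $e(\chi)$ be the product of the primes outside $S^+$ above which $\chi$ ramifies. The conductor of $\chi$ has norm $\ll e(\chi)^{O(1)}$. Let $\mathcal E$ be the set of all $e(\chi)\leq X$ for which the inequality fails on some interval, as $E$, $\sigma$ and $\chi$ vary. Lemma \ref{sieve} gives $|\mathcal E\cap[1,D]|\leq L^CD^{1/2}$ for all $D$, with $C$ fixed. It remains to show that $\mathcal E$ has no element below $L^{2C+6}$.

For such a value of $e(\chi)$, let $E_1\subset E$ be the normal closure over $\Q$ of the compositum of $K$ and the field of $\chi$. Its discriminant is $L^{O(1)}$. By \cite[Theorem 3]{Sta}, an exceptional zero of $\zeta_{E_1}$ comes from a quadratic subfield. This subfield lies in $K$ because $[E_1:K]$ is odd, so the zero is bounded away from $1$. The effective Chebotarev theorem \cite[Theorem 1.3]{LO} applies, since $\log P\geq\lambda^3$. It bounds the sum by $O(P\exp(-c\lambda^{3/2}))$, which suffices.
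\end{proof}

\subsection{Grids}

A \emph{grid} is a subset of $\Qq\cap[1,X]$ of the form $\{Q_0q_1\cdots q_n:q_i\in\B_i\}$, where the $\B_i$ are distinct blocks, $\delta\lambda/2\leq n\leq2\lambda$, and $Q_0$ is a product of at most $\sqrt\lambda$ primes, all at most $y$. On a grid we regard the $q_i$ as independent uniform random variables. For $T\subset\{1,\dots,n\}$ we put $Q_T=Q_0\prod_{i\in T}q_i$.

\begin{lemma}\label{grid}
Up to a proportion $o(1)$ of its elements, $\Qq\cap[1,X]$ is a disjoint union of grids.
\end{lemma}
\begin{proof}
By \cite{Wir} this set has $\asymp XL^{\delta-1}$ elements. For weights $0\leq w(q)\leq2$, \cite[Theorem 01]{HT} gives
\[
\sum_{Q\in\Qq,\,Q\leq X}\ \prod_{q\mid Q}w(q)\ll\frac XL\exp\Big(\sum_{q\leq X\text{ admissible}}\frac{w(q)}q\Big).
\]
Apply Markov's inequality with the weights $(2,1)$, $(1,2)$ and $(1,1/2)$ on the ranges $(q\leq y,\ q>y)$. We find that almost all $Q$ satisfy the required bounds on the numbers of prime factors. Only $O(X\lambda L^{-3})$ of these have two prime factors in one block, or are so close to $X$ that moving the primes within their blocks can give a product larger than $X$.
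\end{proof}

\begin{lemma}\label{small}
Fix $\eta>0$. Uniformly over all grids, with probability $1-o(1)$ we have $|\Sel^*_{Q_T}|\leq L^\eta$ for every $T$.
\end{lemma}
\begin{proof}
Every class in $\Sel_{Q_T}$ has the form $h'+\sum_{j\in T}t_jh_{q_j}$, where $t_j\in\F$ and $h'$ lies in the group $H=H^1(\G_{S^+\cup Q_0},V)$, of order $L^{o(1)}$. Fix $m$. We count $m$-tuples of such classes, keeping only the conditions $x_{q_i}=0$. This bounds $\EE|\Sel_{Q_T}|^m$ by
\[
|\F|^{-m|T|}\sum_{h'\in H^m}\ \sum_{t,w\in(\F^m)^T}\Big|\EE\,\psi\Big(\sum_iw_i\cdot x_{q_i}(h')+\sum_{i,j}(w_i\cdot t_j)\,x_{q_i}(h_{q_j})\Big)\Big|.
\]
If $w_i\cdot t_j\neq0$ for some $i\neq j$, we fix the other primes and apply Lemma \ref{bil}. There are only $L^{O(m)}$ terms, so these contribute $o(1)$.

For the other terms, let $M\subset\F^m$ be the span of the $t_j$. Then $w_i\in M^\perp$, except for at most $m$ indices determined by $t$. So there are $O_m(|\F|^{m|T|})$ such pairs $(t,w)$, and $\EE|\Sel_{Q_T}|^m\leq L^{o(1)}$. There are at most $L^2$ sets $T$. We conclude by \eqref{GW} and Markov's inequality, with $m>3/\eta$.
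\end{proof}

\section{Counting lifts and random relations}

We now count lifts of $\rb$ on average over the level. We then deduce that the relations in Lemma \ref{pres} are no more degenerate than random ones.

\subsection{The moment bound}

Let $A$ be a finite ring, and let $r=(r_v)_{v\in S}$ be lifts of the $\rb|_{\G_v}$ to $A$. A \emph{pair of level $Q$} over $A$ consists of
\begin{itemize}
\item a full lift $\rho:\G_{S\cup Q}\to G(A)$ which is special at $Q$;
\item an element $\gamma\in\Gh(A)^S$ such that $\gamma_v\rho|_{\G_v}\gamma_v^{-1}=r_v$ for all $v\in S$.
\end{itemize}
We give each pair the weight $|\m_A|^{-3}$, and denote the total weight by $Z_Q(A,r)$.

\begin{prop}\label{moment}
Fix $(A,r)$. After removing a proportion $o(1)$ of $\Qq\cap[1,X]$, the average of $Z_Q(A,r)$ is at most $1+o(1)$.
\end{prop}
\begin{proof}
Choose surjections $A=A_m\to\dots\to A_0=\F$ with kernels of length one. Put $\theta=1/(2|\F|)$ and $\eta=\delta\theta^m/10$. In Lemma \ref{cheb}, take $d$ larger than the degrees of the fields $E_{\rho,g}$ attached to these rings. We work in one grid, and all estimates will be uniform.

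Call $Q_T$ \emph{good} if it has no divisor in $\mathcal E$ and $|\Sel^*_{Q_{T'}}|\leq L^\eta$ for all $T'\subset T$. For a pair over $A_\nu$, let $T(\rho)$ be the set of $i$ such that $\rho$ ramifies at $q_i$. Call the pair \emph{good} if $Q_{T(\rho)}$ is good. Call it \emph{regular} if moreover, for each $\mu\leq\nu$, its reduction to $A_\mu$ is unramified at $\theta^\mu n$ or more of the $q_i$. Both properties pass to reductions.

Let $Z_\nu$ be the weight of the regular pairs of level $Q$ over $A_\nu$. Let $Z_\nu'$ be the weight of the good pairs which are not regular but have regular reduction to $A_{\nu-1}$. We shall prove that
\begin{equation}\label{step}
\EE Z_\nu\leq(1+o(1))\,\EE Z_{\nu-1},\qquad\EE Z_\nu'\leq o(1)\,\EE Z_{\nu-1}.
\end{equation}
This suffices. Indeed $Z_0\leq1$, so $\EE Z_m\leq1+o(1)$, and with probability $1-o(1)$ all the $Z'_\nu$ vanish. Almost all $Q$ lie in a grid and are good, by Lemmas \ref{cheb}, \ref{grid} and \ref{small}. For a good $Q$ with all $Z_\nu'=0$ we have $Z_Q(A,r)=Z_m$.

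To prove \eqref{step}, fix $T$, the primes $q_i$ for $i\in T$, and a regular pair $(\rho',\gamma')$ of level $Q_T$ over $A_{\nu-1}$ with $T(\rho')=T$. The complement $U$ of $T$ has at least $5\eta\lambda$ elements. The pair is counted by $Z_{\nu-1}$ exactly when
\[
q_i\in\B_i':=\{q\in\B_i:x_q(\rho')=0\}\quad\text{for all }i\in U.
\]
We condition on this event. The $q_i$ for $i\in U$ are then independent and uniform in $\B_i'$, and $|\B_i'|\gg|\B_i|$ by Lemmas \ref{dens} and \ref{cheb}.

For $J\subset U$, let $C_J$ be $|V|^{-1}$ times the number of good pairs of level $Q$ over $A_\nu$ which lift $(\rho',\gamma')$ and have $T(\rho)=T\cup J$. We claim that
\begin{equation}\label{claim}
\sum_{|J|\leq1}\EE C_J=o(1),\qquad
\EE C_J\leq(1+o(1))\frac{(|\F|-1)^{|J|}}{|\F|^{|U|}}\quad\text{if }|J|\geq2.
\end{equation}
Summing over all $J$ gives the first half of \eqref{step}. Summing over the $J$ with $|U\setminus J|<\theta|U|$ gives the second half, by the law of large numbers.

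\emph{The case $|J|\leq1$.} Choose $j\in U$ with $J\subset\{j\}$, and fix $q_j$. The number of pairs of level $Q_Tq_j$ lifting $(\rho',\gamma')$ is at most $|V|h_S|\Sel_{Q_Tq_j}|\ll L^\eta$. Consider a good one. By Lemmas \ref{dens} and \ref{cheb}, each remaining $q_i$ satisfies $x_{q_i}(\rho)=0$ with conditional probability $1/|\F|+o(1)\leq1/2$. So the first sum in \eqref{claim} is $\ll nL^\eta2^{-|U|}=o(1)$.

\emph{The case $|J|\geq2$.} Let $\iota$ generate the kernel of $A_\nu\to A_{\nu-1}$, and let $\Sigma=S^+\cup Q_T$. The representation $\rho'$ lifts locally to $A_\nu$. It therefore has a lift $\rho_0:\G_\Sigma\to G(A_\nu)$, which we choose independently of the $q_i$ for $i\in U$. The lifts to be counted have the form $(1+\iota h)\rho_0$, where the class of $h$ is
\[
h'+\sum_{j\in J}t_jh_{q_j},\qquad h'\in H^1(\G_\Sigma,V),\quad t\in(\F^\times)^J.
\]
There are $L^{O(1)}$ choices of $(h',t)$. The conditions on $h$ are
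\begin{itemize}
\item[(i)] $h|_{\G_v}\in e_v+\Hh_v$ for $v\in\Sigma$, where the classes $e_v$ depend only on the fixed data;
\item[(ii)] $\iota^{-1}x_{q_i}(\rho_0)+x_{q_i}(h')+\sum_{j\in J}t_j\,x_{q_i}(h_{q_j})=0$ for $i\in U$.
\end{itemize}
Here $x_{q_i}(\rho_0)\in\F\iota$ because $q_i\in\B'_i$. Each class satisfying (i) and (ii) contributes at most $h_S$ to $C_J$.

Fix $(h',t)$. The indicator function of (i) is an average of products $\prod_j\alpha_j(q_j)$ with $|\alpha_j|=1$. Expand the indicator function of (ii) in characters, indexed by $w\in\F^U$. If $w\neq0$, there are $i\neq j$ with $w_it_j\neq0$, because $|J|\geq2$. Fixing the other primes and using Lemma \ref{bil}, we see that such a term is $O(L^{-B})$ for any $B$. The diagonal symbols $x_{q_i}(h_{q_i})$ are absorbed in the coefficients of that lemma. Hence
\[
\mathbb P\big(\text{(i) and (ii)}\big)=|\F|^{-|U|}\,\mathbb P\big(\text{(i)}\big)+O(L^{-B}).
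\]

For given $t$ and given primes, (i) has either no solution $h'$ or exactly $|\Sel_{Q_T}|$ solutions. If it has one, reciprocity gives
\[
\sum_{v\in\Sigma}\langle e_v,g\rangle_v+\sum_{j\in J}t_j\,x^*_{q_j}(g)=0\qquad\text{for all }g\in\Sel^*_{Q_T}.
\]
Now let $t$ also be uniformly random in $(\F^\times)^J$. For $g\neq0$, Lemmas \ref{dens} and \ref{cheb} give
\[
\EE\,\psi\big(t_jx_{q_j}^*(g)\big)=\frac{|\F|\,\mathbb P(g|_{\G_{q_j}}=0)-1}{|\F|-1}=O(1/L).
\]
Averaging over $g$, we see that (i) is solvable with probability at most $|\Sel^*_{Q_T}|^{-1}+O(1/L)$. Altogether,
\[
\EE C_J\leq\frac{(|\F|-1)^{|J|}}{|\F|^{|U|}}\,h_S|\Sel_{Q_T}|\Big(\frac1{|\Sel^*_{Q_T}|}+O(1/L)\Big)+L^{O(1)-B}.
\]
By \eqref{GW} and the goodness of $Q_T$, this proves \eqref{claim} when $B$ is large enough.
\end{proof}

\subsection{Comparison with Haar measure}

Take $A=\F[\eps]$ and the constant lifts $r_v$. Then $Z_Q(A,r)=|\Sel_Q^*|-h_S$, by Lemma \ref{full} and \eqref{GW}. Proposition \ref{moment} thus gives
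\begin{equation}\label{tight}
\lim_{a\to\infty}\ \overline{\mathrm{dens}}\,\{Q:\dim\Sel_Q^*>a\}=0,
\end{equation}
where $\overline{\mathrm{dens}}$ denotes upper density in $\Qq$. Fix local conditions and an integer $a$. Let $\Lambda$ and $b$ be as in Lemma \ref{pres}, and let $\mu$ be the Haar probability measure on the group of $b$-tuples $\phi$ of elements of $\m_\Lambda$. Put $c=\prod_{i\geq1}(1-|\F|^{-i})$.

\begin{theo}\label{haar}
Let $j\geq1$ and let $\A$ be a set of isomorphism classes of $\Rl$-algebras. The set of $Q$ such that $\dim\Sel_Q^*\leq a$ and $R_{Q,\gamma}/\m^j\in\A$ for all $\gamma$ has upper density at most
\[
c^{-2}\,\mu\{\phi:\Lambda/(\phi,\m_\Lambda^j)\in\A\}.
\]
\end{theo}
\begin{proof}
By Lemma \ref{pres} we may assume that every $A\in\A$ has the form $\Lambda/(\phi,\m_\Lambda^j)$, so that $\A$ is finite. Let $r_A$ be the local lifts given by $\Rl\to A$. Choose $\gamma$ at random for the Haar measure. By Lemma \ref{full}, the expected number of $\Rl$-surjections $R_{Q,\gamma}\to A$ is at most $|\m_A|^{-3|S|}Z_Q(A,r_A)$. By Proposition \ref{moment}, our upper density is therefore at most
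\[
\sum_{A\in\A}\frac{|\m_A|^{a-b}}{|\mathrm{Aut}_{\Rl}A|}.
\]

On the other hand, there are at least $c|\m_A|^a$ surjections $\Lambda\to A$ over $\Rl$, hence at least $c|\m_A|^a/|\mathrm{Aut}_{\Rl}A|$ kernels. Any two of these surjections differ by an automorphism of $\Lambda$. So each kernel is generated by $b$ elements modulo $\m_\Lambda^j$. A random $\phi$ lies in a given kernel with probability $|\m_A|^{-b}$, and then generates it modulo $\m_\Lambda^j$ with probability at least $c$. The theorem follows.
\end{proof}

A non-maximal prime of $\Lambda$ has infinite index in $\m_\Lambda$, hence measure zero. Cutting by one $\phi_i$ at a time, we obtain:
\begin{equation}\label{sop}
\text{if $\Lambda'$ is a quotient of $\Lambda$ with $\dim\Lambda'\leq b$, then $\Lambda'/(\phi)$ is finite for almost every $\phi$.}
\end{equation}

\begin{coro}\label{finite}
Suppose that $\dim\Rl\leq3|S|$. For every $\eta>0$, the cardinality of $R_Q$ is bounded outside a set of upper density at most $\eta$. In particular $R_Q$ is finite for almost all $Q$.
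\end{coro}
\begin{proof}
Choose $a$ by \eqref{tight}, and apply Theorem \ref{haar} to the algebras with $\m^{j-1}\neq0$. By \eqref{sop}, the bound tends to $0$ as $j\to\infty$. For the remaining $Q$, Nakayama's lemma shows that $R_Q$ is a quotient of $\Lambda/\m_\Lambda^{j-1}$.
\end{proof}

\section{Benois' conjecture at almost all levels}

In this section we deduce Theorem \ref{main} from a more general statement: a given local representation at $p$ occurs at almost no level.

\begin{theo}\label{local}
Let $r:\G_p\to G(\Qb_p)$ be continuous. For almost all $Q\in\Qq$, there is no lift $\rho:\G_{S\cup Q}\to G(\Zb_p)$ of $\rb$ which is special at $Q$ and whose restriction to $\G_p$ is conjugate to $r$ in $G(\Qb_p)$.
\end{theo}

We also need to know that our sets of newforms are not empty. When dealing with $\Ff(Q)$, we take $S$ to consist of $\infty$ and the primes dividing $Np$.

\begin{prop}\label{exist}
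Whether or not $p$ divides $N$, the set $\Ff(Q)$ is non-empty for almost all $Q$.
\end{prop}

We postpone these two proofs and derive the main theorem first.

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) of the conjecture is \cite[Theorem 1.2]{Ros2}, since $NQ$ is squarefree. Let $f\in\Ff(Q)$. By local-global compatibility, the projectivization of $\rho_f$ is a lift of $\rb$ which is special at $Q$. By \cite{Sai}, $\rho_f|_{\G_p}$ is semistable with non-zero monodromy. Up to unramified twist, its filtered $(\varphi,N)$-module is determined by $k$ and by the Fontaine--Mazur invariant $\Ll(f)$. So all the forms with $\Ll(f)=0$ have the same projective representation $r$ of $\G_p$. Theorem \ref{local} shows that for almost all $Q$ there is no such form. Proposition \ref{exist} completes the proof.
\end{proof}

The same argument excludes any prescribed value of $\Ll(f)$.

Let us recall the dimensions of the local rings. The ring $R_\infty=R_\infty^\square$ is a power series ring in two variables over $W$. For $\ell\neq p$, let $R_\ell$ be the largest reduced $W$-flat quotient of $R_\ell^\square$. If non-zero, it is equidimensional of dimension $4$ \cite[Theorem 3.3.2]{BG}. With these conditions away from $p$ we have
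\begin{equation}\label{dim}
\dim\Rl=\dim R_p+3|S|-4.
\end{equation}

Say that a two-dimensional de Rham representation has \emph{weight $k$} if its determinant is $\chi_{\mathrm{cyc}}^{1-k}$ and its Hodge filtration jumps at $0$ and $k-1$. There are reduced $W$-flat quotients $R_p^{\mathrm{st}}$ and $R_p^{\mathrm{cr}}$ of $R_p^\square$ whose $\Zb_p$-points are the projectivizations of semistable, respectively crystalline, representations of weight $k$. If non-zero, they are equidimensional of dimension $5$. This follows from \cite[Theorems 3.3.4 and 3.3.8]{Kis}, applied to the finitely many linear lifts of $\rb|_{\G_p}$ with the given determinant. Indeed, since $p$ is odd, projective lifts are the same as linear lifts with fixed determinant. All these rings, and their irreducible components, are stable under conjugation.

\begin{proof}[Proof of Theorem \ref{local}]
Let $s_1,\dots,s_e$ be topological generators of $\G_p$. Then $R_p^\square$ is a quotient of a completed local ring of the $W$-scheme $G^e$. Let $\mathcal Z\subset G^e$ be the Zariski closure of the conjugacy class of $(r(s_i))_i$. It is $G$-stable and flat over $W$, and its generic fibre has dimension at most $3$. So it cuts out a quotient $R_p$ of $R_p^\square$ which is stable under conjugation and has dimension at most $4$.

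A lift as in the statement satisfies all the conditions $R_v$. If one of these rings is zero, there is nothing to prove. Otherwise such a lift gives a $W$-algebra homomorphism $R_Q\to\Zb_p$. But $R_Q$ is finite for almost all $Q$, by \eqref{dim} and Corollary \ref{finite}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
At each prime of $S$, take an irreducible component through $\rho_{f_0}$: of $R_\ell$ if $\ell\neq p$, and of $R_p^{\mathrm{st}}$ or $R_p^{\mathrm{cr}}$ according as $p\mid N$ or not. Then $\dim\Rl=3|S|+1$, so $\dim R_Q\geq1$ by Lemma \ref{pres}. Corollary \ref{finite}, applied with the condition at $p$ reduced modulo $p$, shows that $R_Q/p$ is finite for almost all $Q$. For such $Q$ the ring $R_Q$ has a $\Zb_p$-point.

Lift this point to a linear representation with determinant $\chi_{\mathrm{cyc}}^{1-k}$. After a quadratic twist, it is semistable at every prime and unramified outside $NQp$, and it is crystalline at $p$ if $p\nmid N$. It is odd and irreducible of weight $k$, so it comes from a newform $f$ by \cite[Theorem 1.0.4]{Pan}.

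At each $v\mid NQ$ the Frobenius eigenvalues have ratio $v$. For $v\mid Q$ this is the special condition. For $v\mid N$ it holds on the dense open part of our component where the monodromy is non-zero, hence on all of it. By the Ramanujan bound and local-global compatibility, $f$ is Steinberg at these primes. So $f\in\Ff(Q)$.
\end{proof}

\section{Forms of level prime to $p$}

In this section we prove Theorem \ref{cris}. The vanishing of $a_p'(k)$ now says that the global deformation space is tangent to a certain local direction. We shall see that this happens with probability zero for random relations. We take $R_p=R_p^\square$, and $R_\ell$, $R_\infty$ as in \eqref{dim}.

Let $\tilde r$ be a crystalline representation of $\G_p$ of weight $k$, with Frobenius eigenvalues $\alpha,\beta$, whose projectivization $r$ lifts $\rb|_{\G_p}$. Call it \emph{generic} if $\alpha/\beta\notin\{1,p,p^{-1}\}$. The non-generic $r$ form finitely many conjugacy classes over $\Qb_p$. By Theorem \ref{local}, for almost all $Q$ every $f\in\Ff(Q)$ is generic at $p$. The eigencurve is then \'etale over the weight space at its stabilizations of slope $<k-1$, by Coleman's classicality theorem.

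We use the trianguline variety $X_{\mathrm{tri}}$, whose points are triples $(\tilde r,\delta_1,\delta_2)$ with $\delta_i$ characters of $\Q_p^\times$. Suppose that $\tilde r$ is generic and $v_p(\alpha)<k-1$. It defines a point of $X_{\mathrm{tri}}$ with $\delta_1$ unramified, $\delta_1(p)=\alpha$ and $\delta_1\delta_2=\det\tilde r$. By \cite[Th\'eor\`eme 2.6]{BHS}, at this point $X_{\mathrm{tri}}$ has dimension $7$ and is smooth over the four-dimensional space of pairs $(\delta_1,\delta_2)$. So the tangent vectors along which $\delta_1$ and $\delta_2(p)$ are constant form a space of dimension $4$.

Projectivization is injective on this space. Indeed, the Sen weights on $X_{\mathrm{tri}}$ are the weights of the $\delta_i$. Along a vector in the kernel their difference is constant, hence so are $\delta_2$, $\det\tilde r$ and $\tilde r$. We obtain a four-dimensional subspace $D(\tilde r,\alpha)$ of the tangent space of $R_p^\square[1/p]$ at $r$, which varies continuously with $(\tilde r,\alpha)$.

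Fix a large finite extension $E$ of $W[1/p]$, with integers $\oo$ and uniformizer $\varpi$. Let $\Cc$ be the closure of the set of $\oo[\eps]$-points of $R_p^\square$ which lie in some $D(\tilde r,\alpha)$ with $(\tilde r,\alpha)$ defined over $\oo$. It is stable under conjugation. The crystalline pairs $(\tilde r,\alpha)$ over $\oo$ with $v_p(\alpha)<k-1$, generic or not, form a compact set. Hence every point of $\Cc$ lies above a crystalline $r$, and the fibre of $\Cc$ above a generic $r$ is contained in finitely many spaces $D(\tilde r,\alpha)$.

A \emph{bad vector} of an $\Rl$-algebra $R$ is a local $W$-algebra homomorphism $x+\eps\partial:R\to\oo[\eps]$ whose restriction to $R_p^\square$ lies in $\Cc$, and such that $\partial\not\equiv0\bmod\varpi$.

\begin{lemma}\label{null}
For $\mu$-almost every $\phi$, the algebra $\Lambda/(\phi)$ has no bad vector.
\end{lemma}
\begin{proof}
Let $\Lambda'=\Lambda/I$ be the quotient defined by $R_p^{\mathrm{cr}}$. It is reduced and $W$-flat of dimension $b+1$. The point $x$ under a bad vector is a zero of $\phi$ on $\mathrm{Spec}\,\Lambda'[1/p]$. We claim that for almost every $\phi$ these zeros are finite in number, and each of them has the following properties:
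\begin{itemize}
\item[(i)] it is generic at $p$, and lies above a smooth point of each $R_\ell[1/p]$;
\item[(ii)] $d\phi$ is injective on the tangent space $T_x'$ of $\Lambda'[1/p]$ at $x$.
\end{itemize}
The points violating (i) lie in a quotient of dimension at most $b$, so \eqref{sop} gives (i). Also by \eqref{sop}, $\Lambda'/(p,\phi)$ is finite for almost every $\phi$. For such a $\phi$, the map $t_i\mapsto\phi_i$ makes $\Lambda'$ finite over $W[[t_1,\dots,t_b]]$. As $\Lambda'$ is reduced, this map is \'etale outside the zeros of a non-zero power series. Thus $\phi-t$ satisfies (ii) for almost every $t\in(pW)^b$. The claim follows from Fubini's theorem and the invariance of $\mu$ under translation.

Fix such a $\phi$. Let $u_1,\dots,u_e$ generate $I$, and consider the tuples
\[
\phi_i^w=\phi_i+\sum_lw_{il}u_l,\qquad w_{il}\in W.
\]
They have the same zeros on $\mathrm{Spec}\,\Lambda'$ as $\phi$. Take such a zero $x$, and one of the finitely many spaces $D(\tilde r,\alpha)$ above it. Let $D_x$ be the space of tangent vectors of $\Lambda[1/p]$ at $x$ whose component at $p$ lies in $D(\tilde r,\alpha)$. By (i),
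\[
\dim D_x=4+3(|S|-2)+2+a=b.
\]
The $du_l$ span the annihilator of $T_x'$. So, as $w$ varies over $\Qb_p$, the differential $d\phi^w$ runs through all the linear maps extending $d\phi|_{T_x'}$. By (ii), one of these is injective on $D_x$. Hence $\det(d\phi^w|_{D_x})$ is a non-zero polynomial in $w$, and it vanishes on a null subset of $W^{be}$. For almost every $w$, therefore, $\Lambda/(\phi^w)$ has no bad vector. We conclude by Fubini's theorem again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cris}]
Non-emptiness and \'etaleness have been proved. Fix $\eta>0$, and apply Corollary \ref{finite} with the condition $R_p^{\mathrm{cr}}/p$. Outside a set of upper density $\eta$, the crystalline quotient of $R_Q$ is a $W$-module with a bounded number of generators. There are finitely many $p$-adic fields of bounded degree. So we can choose $E$ such that, for these $Q$ and all $f\in\Ff(Q)$, both $\rho_f$ and the roots of the Hecke polynomial at $p$ are defined over $\oo$. By \eqref{tight}, we may also assume that $\dim\Sel_Q^*\leq a$, after discarding another set of upper density $\eta$.

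Suppose that $f\in\Ff(Q)$ is generic at $p$, and that $a_p'(k)=0$ at a stabilization with eigenvalue $\alpha$ of slope $<k-1$. A small disc in the eigencurve around this point maps to the generic fibre of $R_Q$ and to $X_{\mathrm{tri}}$, because a Zariski dense set of its classical points does. On this disc $\delta_1$ is unramified, $\delta_1(p)=a_p(\kappa)$ and $\delta_1(p)\delta_2(p)=1$.

The tangent vector to the disc thus gives a tangent vector of $R_Q[1/p]$ whose component at $p$ lies in $D(\rho_f|_{\G_p},\alpha)$. It is non-zero, since the difference of the Sen weights varies. This linear condition on a tangent vector is defined over $E$, so we may take the vector to be $E$-rational. After scaling, it is a bad vector of $R_{Q,\gamma}$ for every $\gamma$.

Let $\A_j$ be the set of classes of the algebras $R/\m^j$, where $R$ has a bad vector. The sets $\{\phi:\Lambda/(\phi,\m_\Lambda^j)\in\A_j\}$ decrease with $j$. If $\phi$ lies in all of them, then $\Lambda/(\phi)$ has a bad vector modulo every power of $\varpi$. By compactness it then has a bad vector. By Lemma \ref{null}, the measures of these sets tend to $0$. Theorem \ref{haar} now shows that the exceptional levels have upper density at most $2\eta$, and $\eta$ is arbitrary.
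\end{proof}

\appendix
\section{A large sieve for Artin characters}

We prove Lemma \ref{sieve} by the Hal\'asz--Montgomery method.

Set $\chi(\q)=0$ for the primes of norm at most $4d^2$, and extend $\chi$ completely multiplicatively to ideals. Let $\chi\neq\chi'$ be two of the characters considered. Then $\sum_\n\chi(\n)\overline{\chi'(\n)}\,\mathrm N\n^{-s}$ is the Artin $L$-function of $\chi\overline{\chi'}$, times an Euler product which converges absolutely and is $\ll Y^{O(1)}$ for $\mathrm{Re}\,s\geq3/4$.

The character $\chi\overline{\chi'}$ does not contain the trivial character. It factors through a supersolvable, hence monomial, group. So its $L$-function is a product of $O(1)$ entire Hecke $L$-functions. The convexity bound and Mellin inversion give, for $T\geq2$ and a fixed $C$,
\[
\sum_\n\chi(\n)\overline{\chi'(\n)}\,e^{-\mathrm N\n/T}\ll Y^CT^{3/4}.
\]
For $\chi=\chi'$, Rankin's trick bounds the same sum by $O(T(\log T)^C)$.

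Let $m=\lceil16C\log(2Y)/\log P\rceil$, so that $m\ll L$, and let $T=(2P)^m$. Write
\[
\Big(\sum_\q a_\q\chi(\q)\Big)^m=\sum_{\mathrm N\n\leq T}b_\n\chi(\n).
\]
We have $|b_\n|\leq m!$ and $\sum|b_\n|\leq(c_0P)^m$ for a fixed $c_0$, hence $\sum|b_\n|^2\leq(c_0mP)^m$. Suppose that $M$ characters satisfy the inequality of the lemma. Add the corresponding sums, multiplied by suitable numbers of modulus one, and apply the Cauchy--Schwarz inequality. We get
\[
M^2(PL^{-B})^{2m}\ll(c_0mP)^m\big(MT(\log T)^C+M^2Y^CT^{3/4}\big).
\]
Since $P\geq\exp(\lambda^3)$, the ratio of the last term on the right to the left-hand side is at most $Y^CP^{-m/8}\leq P^{-m/16}$. This term can be absorbed, and we find $M\leq L^{O(m)}$. Finally $m\ll1+\lambda^{-3}\log Y$, so $M\leq L^{O(1)}Y^{O(1/\lambda^2)}$. \qed

\end{document}
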